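# Random Access to Grammar-Compressed Strings Needs Logarithmic Time in Linear Space

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $S$ be a string of length $N$ generated by a grammar of size $n$. Bille, Landau, Raman, Sadakane, Satti and Weimann showed how to retrieve any character of $S$ in $O(\log N)$ time from $O(n)$ words. The best lower bound for this space has been $\Omega(\log N/\log\log N)$, and it has remained open whether $o(\log N)$ time is possible.

We prove that it is not. For $N^{\epsilon}\le n\le N^{1-\epsilon}$, every data structure of $O(n)$ words needs $\Omega(\log N)$ cell probes per query, even for binary strings and with bounded-error randomization. More generally, we determine the whole time-space trade-off for grammars with $n\ge N^\epsilon$, and for run-length grammars with $n\ge C\log N$, where $C$ is a constant. For grammars in which all lengths are powers of two, we show that the optimal time in $O(n)$ words is $\Theta(\log N/\log(2\log N/\log n))$ whenever $\log^2N\le n\le N^{1-\epsilon}$. The logarithmic lower bound extends to grammar-compressed trees and Lempel-Ziv parsings.

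The proofs rest on new families of nearly orthogonal strings that all have small grammars.

## 1 Introduction

A compressed collection of texts is most useful when small pieces of it can be read without unpacking the rest. The basic task is *random access*: store a compressed string $S$ so that $S[i]$ can be reported for any given $i$. Ideally the data structure is only a constant factor larger than the compressed string. This paper asks how fast such a data structure can be.

We work with grammar compression. A *straight-line program* (SLP) is an acyclic grammar with one rule for each variable, of the form $X\to YZ$ or $X\to a$. Its *size* is the number of rules. A *run-length SLP* (RLSLP) may also have rules $X\to Y^k$. We call an SLP *aligned* if $Y$ and $Z$ generate strings of equal length in every rule $X\to YZ$. Equivalently, all lengths are powers of two.

Throughout, the input is a grammar of size at most $n$ that generates a string of length at most $N$ over an alphabet of size $\sigma$. Logarithms are binary, and $[k]=\{1,\dots,k\}$.

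Bille et al. [3] achieved $O(\log N)$ query time for SLPs with $O(n)$ words. Duyster and Kociumaka [6] list as the most important open problem on this topic whether $o(\log N)$ time is possible in the same space when $n\le N^{1-\Omega(1)}$; see also [4]. They single out aligned SLPs as a case that seems as difficult as the general one.

### Our Results

Our lower bounds hold in the cell-probe model, and hence on the word RAM. A data structure occupies $s=Mw$ bits, divided into $M$ cells of $w$ bits. The query time is the worst-case number of cells read. Preprocessing and queries may share random bits, and each answer need only be correct with probability $2/3$. Below, $C$ is a sufficiently large absolute constant and $\epsilon>0$ is an arbitrary constant.

**Theorem 1.** *Let $w=\Theta(\log N)$. Any data structure of $O(n)$ words for random access to binary strings has query time $\Omega(\log N)$*

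*(i) for SLPs, even aligned ones, if $N^\epsilon\le n\le N^{1-\epsilon}$;*

*(ii) for RLSLPs, if $C\log N\le n\le N^{1-\epsilon}$.*

Thus the query time of [3] is optimal in linear space. Theorem 1 is one point on a trade-off. Define

$$
\Phi(B)=1+\min\left\{\frac Bw,\ \frac{\log(2+N\log\sigma/B)}{\log(2+s/B)}\right\}.
$$

Changing $B$ or $s$ by a constant factor changes $\Phi$ by at most a constant factor.

**Theorem 2.** *Let $2\le\sigma\le N$ and $C\log N\le n\le N$. For every $w\ge1$, any random access data structure of $s$ bits has query time $\Omega(\Phi(B))$, where*

*(i) $B=n\log(n/\log N)$ for SLPs, even aligned ones;*

*(ii) $B=n\log N$ for RLSLPs.*

In both cases of Theorem 1 we have $B=\Theta(n\log N)$ and $s=O(B)$. Hence $\Phi(B)=\Theta(\log N)$, and Theorem 1 follows.

For aligned SLPs with $n=N^{o(1)}$, the bounds of [3, 6] can be improved by a simple construction.

**Theorem 3.** *Let $2\le\sigma\le n\le N$, $w\ge\log N$ and $\tau\ge2$. On the word RAM, an aligned SLP can be stored in $O(\tau n\log n)$ bits with query time $O\big(1+\log_\tau(2+\frac{N\log\sigma}{n\log n})\big)$.*

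Take $w=\Theta(\log N)$ and $\tau=2\log N/\log n$. For $\log^2N\le n\le N^{1-\epsilon}$, Theorems 2 and 3 show that the optimal query time for aligned SLPs in $O(n)$ words is

$$
\Theta\left(\frac{\log N}{\log(2\log N/\log n)}\right). \tag{1}
$$

Adding the upper bound of [6] gives the following characterization.

**Theorem 4.** *In the setting of Theorem 2, let $w\ge\log N$ and $s\ge\max\{B,w\}$. The optimal number of probes with $O(s)$ bits is $\Theta(\Phi(B))$ in each of these cases:*

*(i) RLSLPs, with $B=n\log N$;*

*(ii) aligned SLPs, with $B=n\log n$, if $n\ge\max\{\sigma,\log^{1+\epsilon}N\}$;*

*(iii) general SLPs, with $B=n\log n$, if $n\ge\max\{\sigma,\log^{1+\epsilon}N\}$ and either $n\ge N^\epsilon$ or $s\ge B(\log N/\log n)^{1+\epsilon}$.*

*Remark.* We do not settle general SLPs with $n=N^{o(1)}$ in $O(n)$ words. There, for $n\ge\log^2N$, our lower bound is (1) and the best upper bound is $O(\log N)$. Section 9 explains the obstacle.

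### Related Work

**Upper bounds.** Rytter [18] and Charikar et al. [5] balance a grammar at the cost of a logarithmic factor in its size, which gives $O(\log N)$ query time. Bille et al. [3] removed the space overhead. Ganardi, Jeż and Lohrey [8] later showed that balancing itself costs only a constant factor. Together with Belazzougui et al. [1], this gives $O(\log N/\log\log N)$ time in $O(n\log^\epsilon N)$ words. The best general trade-off is that of Duyster and Kociumaka [6], stated in Section 7.

**Lower bounds.** Verbin and Yu [20] proved $\Omega(\log N/\log\log N)$ for $n\log^{O(1)}N$ words. The closest work to ours is [6], whose lower bound is tight when $s\ge n\log N\cdot(w\log N)^\epsilon$ and $n=\Omega(w^{1+\epsilon}\log N)$. Both results rest on the hardness of lopsided set disjointness [17]. Neither distinguishes $O(n)$ words from $n\log^\epsilon N$ words. Theorem 2 has no condition on $s$ or $w$.

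**Cell sampling.** Our tool for linear space is cell sampling, due to Siegel [19], Panigrahy, Talwar and Wieder [16], and Larsen [14]. Versions for one-bit answers with errors are known, for example [15], as are related bounds for pseudorandom families of strings [11, 13]. Lemma 1 below is a standard argument of this kind. Our contribution is to show that grammars can generate families to which it applies, with only a constant-factor loss.

### Overview

Section 2 shows that random access is hard on any large family of nearly orthogonal strings. For Theorem 1 we need $2^{\Omega(n\log N)}$ strings with pairwise correlation $N^{-\Omega(1)}$, each with a grammar of size $n$. Up to the constant in the exponent, this is the number of all such grammars.

Our grammars are layered graphs that alternate between a fixed expander and freely chosen permutations. Section 3 proves that any set of paths that is not too sparse must branch at a constant fraction of the vertices. In Section 4 we apply this to the paths on which two grammars agree. Each branching vertex lets us describe one pointer of the first grammar with half the usual number of bits, so few grammars correlate with a given one. This already yields a logarithmic lower bound.

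Section 5 extends the construction to all compression ratios and alphabets. Section 6 stores the information in run lengths instead of pointers. Section 7 gives the upper bounds, and Section 8 treats trees and Lempel-Ziv parsings.

## 2 Hard Families of Strings

A *sign string* is a string over $\{+1,-1\}$, and $-X$ is the entrywise negation of $X$. For real vectors of length $m$, put $\langle X,Y\rangle=\frac1m\sum_iX[i]Y[i]$. For sign strings we call this their *correlation*.

A *$(\beta,\ell)$-code* is a set of at least $2^\beta$ sign strings of equal length, any two of which have correlation at most $2^{-\ell}$. The following lemma combines cell sampling with the usual proof of the Johnson bound.

**Lemma 1.** *Let $\beta\ge2\ell>0$. If a data structure of $s$ bits supports random access to the strings of a $(\beta,\ell)$-code with $t$ probes, then*

$$
t\ge\min\left\{\frac{\beta}{2w},\ \frac{\ell}{16\log(2+s/\beta)}\right\}.
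$$

*Proof.* The code $\mathcal C$ contains two different strings, so $t\ge1$. We may therefore assume $\ell\ge12$. We may also assume that $t\le M$ and that every query reads exactly $t$ distinct cells.

Let $A_S$ be the sign string of answers on input $S$. Fix the random bits so that the average of $\langle S,A_S\rangle$ over $S\in\mathcal C$ is at least $1/3$.

Put $k=\min\{M,\lfloor\beta/(2w)\rfloor\}$. If $t>k$, then $t\ge\beta/(2w)$ and we are done. Otherwise, choose a uniformly random set $K$ of $k$ cells. It contains all cells read by a given query on a given input with probability

$$
p=\binom kt\Big/\binom Mt\ge\left(\frac{k}{eM}\right)^t.
$$

Let $f_S[i]=A_S[i]$ if query $i$ on input $S$ reads only cells of $K$, and let $f_S[i]=0$ otherwise. Fix $K$ so that the average of $\langle S,f_S\rangle$ is at least $p/3$.

The contents of $K$ determine $f_S$, since we can simulate each query until it either finishes or leaves $K$. Partition $\mathcal C$ by these contents into at most $2^{kw}\le2^{\beta/2}$ classes. The mean $\mu$ of the strings in a class $G$ satisfies $\langle\mu,\mu\rangle\le1/|G|+2^{-\ell}$. By Cauchy-Schwarz, the average of $\langle S,f_S\rangle$ over $G$ is at most the square root of this bound. Concavity now gives

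$$
\frac p3\le\sum_G\frac{|G|}{|\mathcal C|}\sqrt{\frac1{|G|}+2^{-\ell}}
\le\sqrt{2^{-\beta/2}+2^{-\ell}}\le\sqrt2\cdot2^{-\ell/2}.
$$

Hence $t\log(eM/k)\ge\ell/2-3\ge\ell/4$. Since $k\ge1$, we have $k\ge\min\{M,\beta/(4w)\}$. Thus $eM/k\le e\max\{1,4s/\beta\}\le(2+s/\beta)^4$, and the lemma follows. ∎

## 3 Forks in Expander Walks

### The Layered Graph

We use the Margulis-Gabber-Galil expanders ([7]; see [12, Theorem 8.2]). For every $r\ge1$ there is an 8-regular undirected multigraph on $\mathbb Z_r^2$, given by four permutations and their inverses, whose eigenvalues other than the first have absolute value at most $5\sqrt2$.

Take the 19th power of this graph, and fix the constants

$$
d=8^{19},\qquad D=2d=2^{58}.
$$

For every power of four $W$, we obtain permutations $\Gamma_1,\dots,\Gamma_d$ of $[W]$ whose average transition matrix $A$ satisfies

$$
\|A-J\|\le(5\sqrt2/8)^{19}<1/10 .
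$$

Here all entries of $J$ are $1/W$, and $\|\cdot\|$ is the spectral norm.

Let $L\ge1$, and let $\pi=(\pi_1,\dots,\pi_L)$ be any tuple of permutations of $[W]$. A *route* is an element

$$
x=(u_0,a_1,b_1,\dots,a_L,b_L)\in\mathcal X=[W]\times([d]\times\{0,1\})^L .
$$

Under $\pi$, the route defines a walk by

$$
v_j=\Gamma_{a_j}(u_{j-1}),\qquad
u_j=\begin{cases}v_j&\text{if }b_j=0,\\ \pi_j(v_j)&\text{if }b_j=1.\end{cases}
$$

We write $\mathrm{end}_\pi(x)=u_L$.

### Counting Forks

Let $P\subseteq\mathcal X$. A pair $(j,v)\in[L]\times[W]$ is a *fork* of $P$ under $\pi$ if $P$ contains two routes that agree up to and including $a_j$, have $v_j=v$, and differ in $b_j$.

**Lemma 2.** *For every $\pi$, a set $P$ with $|P|\ge2^{-L/4}|\mathcal X|$ has more than $WL/8$ forks.*

*Proof.* Suppose that $P$ has at most $WL/8$ forks. Let $f(x)$ be the number of indices $j$ for which $(j,v_j)$ is a fork. Expectations below are over a uniform route $x$.

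First we show that

$$
\mathbb E\big[\mathbf 1_P(x)\,2^{L-f(x)}\big]\le1. \tag{2}
$$

Generate a route from left to right, choosing $u_0$ and each $a_j$ uniformly. If $(j,v_j)$ is a fork, choose $b_j$ uniformly. Otherwise, at most one value of $b_j$ allows the current prefix to be completed to a route of $P$. Take that value, or $0$ if there is none. This process outputs each $x\in P$ with probability $2^{L-f(x)}/|\mathcal X|$, which proves (2).

Next we bound $\mathbb E[2^{f(x)}]$ by the matrix method used for expander Chernoff bounds [9]. Let $\gamma_jW$ be the number of forks with first coordinate $j$. Let $E_j$ be the diagonal matrix whose entry at $v$ is $2$ if $(j,v)$ is a fork and $1$ otherwise. Let $Q_j$ be the transition matrix from $v_j$ to $u_j$. It is an average of two permutation matrices, so $\|Q_j\|\le1$. Therefore

$$
\mathbb E[2^{f(x)}]=\frac1W\,\mathbf 1^{\mathsf T}(AE_1Q_1)\cdots(AE_LQ_L)\mathbf 1\le\prod_j\|AE_j\|.
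$$

Each factor satisfies

$$
\|AE_j\|\le\|JE_j\|+2\|A-J\|\le\sqrt{1+3\gamma_j}+\tfrac15\le\tfrac65+\tfrac32\gamma_j .
$$

The average of the $\gamma_j$ is at most $1/8$. By the inequality of arithmetic and geometric means,

$$
\mathbb E[2^{f(x)}]\le\left(\tfrac65+\tfrac3{16}\right)^L<2^{L/2}. \tag{3}
$$

Finally, Cauchy-Schwarz with (2) and (3) gives

$$
\Pr[x\in P]^2\le\mathbb E\big[\mathbf 1_P(x)2^{L-f(x)}\big]\cdot\mathbb E\big[2^{f(x)-L}\big]<2^{-L/2}.
$$

This contradicts the assumption on $|P|$. ∎

## 4 A Logarithmic Lower Bound in Linear Space

### Choosing the Permutations

Call two tuples $\pi,\pi'$ *close* if $\mathrm{end}_\pi(x)=\mathrm{end}_{\pi'}(x)$ for at least a $2^{-L/4}$ fraction of the routes.

**Lemma 3.** *If $W\ge D^{4L}$, there is a set of at least $W^{WL/32}$ tuples, no two of which are close.*

*Proof.* Fix $\pi'$. We count the tuples $\pi$ close to it, including $\pi'$ itself. Given such a $\pi$, let $P$ be the set of routes on which the two endpoints agree, and let $F$ be the set of its forks under $\pi$. By Lemma 2, $|F|>WL/8$.

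For a suffix $y\in([d]\times\{0,1\})^{L-j}$, let $g_y$ be the map $u_j\mapsto u_L$ that it defines under $\pi$. This map is a permutation and depends only on $y$ and $\pi_{j+1},\dots,\pi_L$. Define $g'_y$ in the same way under $\pi'$.

Consider a fork $(j,v)$. It is witnessed by two routes of $P$ with a common prefix ending in $a_j$. One continues with $b_j=0$ and a suffix $y$, and the other with $b_j=1$ and a suffix $z$. Let $v'$ be the vertex that the common prefix reaches under $\pi'$. Since both routes lie in $P$,

$$
g_y(v)=g'_y(v'),\qquad g_z(\pi_j(v))=g'_z(\pi'_j(v')).
$$

Eliminating $v'$ gives

$$
\pi_j(v)=\big(g_z^{-1}\circ g'_z\circ\pi'_j\circ(g'_y)^{-1}\circ g_y\big)(v). \tag{4}
$$

We can therefore describe $\pi$ by the set $F$, a pair $(y,z)$ for each fork, and the value $\pi_j(v)$ for each $(j,v)\notin F$. From this description, (4) recovers $\pi_L,\pi_{L-1},\dots,\pi_1$ in turn.

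A pair $(y,z)$ has at most $D^{2L}\le\sqrt W$ possible values. So the number of tuples close to $\pi'$ is at most

$$
\sum_{F:\,|F|>WL/8}W^{|F|/2}\,W^{WL-|F|}\le2^{WL}\,W^{15WL/16}.
$$

There are $(W!)^L\ge(W/e)^{WL}$ tuples in all. As in the Gilbert-Varshamov bound, repeatedly select a tuple and discard those close to it. This selects at least $(W^{1/16}/(2e))^{WL}$ tuples. Since $W\ge D^4>(2e)^{32}$, this number is at least $W^{WL/32}$. ∎

### From Permutations to Grammars

Let $Z_1,\dots,Z_W$ be sign strings of equal length, called *leaves*, generated by variables of a common aligned grammar. Define $S_\pi$ as the concatenation of $Z_{\mathrm{end}_\pi(x)}$ over all routes $x$ in lexicographic order. If $U_{L,u}$ is the variable for $Z_u$, then $S_\pi$ is generated by

$$
\begin{aligned}
\mathrm{Start}&\to U_{0,1}\,U_{0,2}\cdots U_{0,W},\\
U_{j-1,u}&\to V_{j,\Gamma_1(u)}\cdots V_{j,\Gamma_d(u)},\\
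V_{j,v}&\to U_{j,v}\,U_{j,\pi_j(v)} .
\end{aligned} \tag{5}
$$

Both $W$ and $d$ are powers of two, so each right-hand side can be replaced by a complete binary tree of rules. The result is an aligned SLP with at most $(d+1)WL$ rules besides those for the leaves. Moreover,

$$
\langle S_\pi,S_{\pi'}\rangle=\mathbb E_x\big\langle Z_{\mathrm{end}_\pi(x)},Z_{\mathrm{end}_{\pi'}(x)}\big\rangle. \tag{6}
$$

As leaves we first use the rows of the $W\times W$ Sylvester-Hadamard matrix, which are pairwise orthogonal. They are built from the one-symbol string $+1$ by $H_{0v}=H_vH_v$ and $H_{1v}=H_v(-H_v)$, where $v$ is a bit string. Fewer than $4W$ aligned rules generate all the strings $\pm H_v$.

With these leaves, (6) is exactly the fraction of routes whose endpoints agree. For $W=D^{4L}$, the length of $S_\pi$ is $W^2D^L=D^{9L}$. Lemma 3 thus gives the following.

**Lemma 4.** *Let $L\ge1$ and $W=D^{4L}$. There is a $(\frac1{32}WL\log W,\ L/4)$-code whose strings have length $D^{9L}$, nonnegative pairwise correlations, and aligned SLPs of size $O(WL)$.*

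With $N=D^{9L}$ and $n=\Theta(WL)$, this code has $\beta=\Theta(n\log N)$ and $\ell=\Theta(\log N)$. By Lemma 1, a data structure of $O(n)$ words of $\Theta(\log N)$ bits needs $\Omega(\log N)$ probes. This proves Theorem 1(i) at $n=N^{4/9+o(1)}$.

## 5 Extending the Bound to All Compression Ratios

### Weakly Compressible Strings

When $n$ is close to $N$, Hadamard leaves are too long. We obtain shorter ones by iterating the map $v\mapsto(v,\alpha v)$ of the Wozencraft ensemble.

**Lemma 5.** *Let $W=2^k$ with $k\ge1$, and let $L\ge1$. There are $W$ leaves of a common length at most $2^Lk$, with pairwise correlation at most $2\cdot2^{-L/2}$, generated by at most $(L+2)W$ aligned rules.*

*Proof.* Identify $[W]$ with the field $\mathbb F_{2^k}$ and fix a basis over $\mathbb F_2$. Let $h$ be the power of two with $k/2<h\le k$. Let $Z^0_v$ consist of the first $h$ coordinates of $v$, with each bit $b$ written as $(-1)^b$. For nonzero field elements $\alpha_1,\dots,\alpha_L$ to be chosen, define

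$$
Z^j_v=Z^{j-1}_v\,Z^{j-1}_{\alpha_jv}.
$$

The leaves are the strings $Z^L_v$, of length $h2^L$. All sign strings of lengths $1,2,4,\dots,h$ together need at most $2\cdot2^h\le2W$ rules. The recursion adds $LW$ rules.

Let $\psi_j(v)$ be the sum of the entries of $Z^j_v$. The entrywise product of $Z^j_v$ and $Z^j_{v'}$ is $Z^j_{v+v'}$. It therefore suffices to bound $\psi_L(v)$ for $v\ne0$.

Put $\theta=2^{-L/2}$, and let $\Psi_j$ be the average of $e^{\theta\psi_j(v)}$ over nonzero $v$. Since $\psi_0$ is largest at $v=0$, including $0$ does not decrease this average for $j=0$. Thus $\Psi_0\le(\cosh\theta)^h\le e^{\theta^2h/2}$.

If $v$ and $\alpha_j$ are independent uniform nonzero elements, then so are $v$ and $\alpha_jv$. The average of $\Psi_j$ over $\alpha_j$ is therefore $\Psi_{j-1}^2$. Choose each $\alpha_j$ in turn so that $\Psi_j\le\Psi_{j-1}^2$. Then $\Psi_L\le\Psi_0^{2^L}\le e^{h/2}$.

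For every $v\ne0$ we get $e^{\theta\psi_L(v)}\le2^ke^{h/2}\le e^{2h}$. Hence $\psi_L(v)/(h2^L)\le2\cdot2^{-L/2}$. ∎

Use these leaves in (5) with the tuples of Lemma 3. By (6), the correlations are at most $2^{-L/4}+2\cdot2^{-L/2}$, which is at most $2^{-L/8}$ for $L\ge8$. This proves the next lemma.

**Lemma 6.** *Let $L\ge8$, and let $W\ge D^{4L}$ be a power of four. There is a $(\frac1{32}WL\log W,\ L/8)$-code whose strings have length at most $D^{2L}W\log W$ and aligned SLPs of size $O(WL)$.*

### Highly Compressible Strings

When $n=N^{o(1)}$, the condition $W\ge D^{4L}$ allows too few layers. We overcome this with tensor products.

**Lemma 7.** *Let $r,L\ge1$ and $W=D^{4L}$. There is a $(\frac1{128}rWL\log W,\ rL/8)$-code whose strings have length $D^{9rL}$ and aligned SLPs of size $O(rWL)$.*

*Proof.* Let $X\otimes Y$ be the string obtained from $X$ by replacing each $+1$ with $Y$ and each $-1$ with $-Y$. Then $\langle X\otimes Y,X'\otimes Y'\rangle=\langle X,X'\rangle\langle Y,Y'\rangle$.

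Let $\mathcal C$ be the code of Lemma 4, and let $Q=|\mathcal C|\ge16$. At most $2^rQ^{r/2}$ tuples of $\mathcal C^r$ differ from a given tuple in at most $r/2$ coordinates. Greedy selection therefore gives at least $(\sqrt Q/2)^r\ge Q^{r/4}$ tuples, any two of which differ in more than $r/2$ coordinates.

Map each selected tuple $(X_1,\dots,X_r)$ to $X_1\otimes\dots\otimes X_r$. The correlation of two images is a product of numbers in $[0,1]$, more than $r/2$ of which are at most $2^{-L/4}$. It is thus at most $2^{-rL/8}$.

For the grammar, put $T_i=X_i\otimes\dots\otimes X_r$. Two copies of the SLP of $X_r$, one with negated terminals, generate $T_r$ and $-T_r$. For $i<r$, take two copies of the SLP of $X_i$. Replace a variable that generates a single sign $a$ by the variable for $aT_{i+1}$ in the first copy, and by the variable for $-aT_{i+1}$ in the second. These copies generate $T_i$ and $-T_i$. The resulting SLP is aligned and has size $O(rWL)$. ∎

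### Choosing the Parameters

**Lemma 8.** *There are constants $C_0\ge2$ and $c>0$ with the following property. Let $m\ge2$, $n\ge C_0\log m$ and $B_m=n\log(n/\log m)$. If $m\ge C_0B_m$, there is a $(cB_m,\ c\log(m/B_m))$-code whose strings have length at most $m$ and aligned SLPs of size at most $n$.*

*Proof.* Let $\kappa\ge2$ be a constant such that the sizes in Lemmas 6 and 7 are at most $\kappa WL$ and $\kappa rWL$. We take $C_0$ sufficiently large, which also makes $n$ large.

*Case $m\ge n^3$.* Let $L\ge1$ be the largest integer with $W=D^{4L}\le n/(\kappa\log m)$. Then $W=\Theta(n/\log m)$ and $\log W=\Theta(\log(n/\log m))$.

Let $r$ be the largest integer with $D^{9rL}\le m$. Since $D^{9L}=W^{9/4}\le m$, we have $r\ge1$. Hence $rL=\Theta(\log m)$, and also $rL\le\log m$. Lemma 7 gives SLPs of size at most $\kappa W\log m\le n$, with $\beta=\Omega(B_m)$ and $\ell=\Omega(\log m)$.

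*Case $m<n^3$.* Here $\frac12n\log n\le B_m\le n\log n$. Put $\lambda=\log(m/B_m)$, so that $\log C_0\le\lambda\le2\log n$. Let $L=\lfloor\lambda/(16\log D)\rfloor\ge8$, and let $W$ be the largest power of four with $\kappa WL\le n$. Then

$$
W\ge n/(4\kappa L)\ge\sqrt n\ge2^{\lambda/4}\ge D^{4L},
$$

so Lemma 6 applies. Since $W\le n/2$, the length is at most $D^{2L}W\log W\le2^\lambda B_m=m$. We have $\beta=\Omega(n\log n)$ and $\ell=\Omega(\lambda)$. ∎

*Proof of Theorem 2(i).* Let $q$ be the power of two with $\frac12\log\sigma<q\le\log\sigma$, and put $m=Nq$. Then $N\le m\le N^2$. For large $C$ it follows that $n\ge C_0\log m$ and $B/2\le B_m\le B$.

Every data structure needs at least one probe. If $m<C_0B_m$, then $\Phi(B)=O(1)$ and we are done.

Otherwise, take the code of Lemma 8. Its strings have a common length that is a power of two. As there are at least $2^{cB_m}$ of them, this length is at least $cB_m\ge cn\ge q$.

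Regard each aligned block of $q$ signs as one character. This gives strings of length at most $N$ over $2^q\le\sigma$ characters. They have aligned SLPs of size at most $n$: give each variable of length $q$ a terminal rule, and delete the shorter variables.

One query to the new string answers any query to the sign string. Also $cB_m\ge2c\log(m/B_m)$, since $B_m\ge n\ge2\log m$. Lemma 1 therefore applies and gives $t=\Omega(\Phi(B))$. ∎

## 6 Run-Length Grammars

A pointer carries only $\log n$ bits, whereas a run length can carry $\Theta(\log N)$ bits. To exploit this, we let every $\pi_j$ be the identity and use runs to shift the copies of a single leaf.

### Choosing the Shifts

Let $W\ge1$ be any power of four, let $L\ge8$, and put $R=D^{4L}$. A *table* is a map $\rho:[L]\times[W]\to[R]$. It assigns to each route $x$ the value

$$
\mathrm{shift}_\rho(x)=\sum_{j=1}^Lb_j\,\rho(j,v_j).
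$$

The vertices $v_j$ do not depend on $\rho$. Call two tables *close* if their shifts agree on at least a $2^{-L/4}$ fraction of the routes.

**Lemma 9.** *There is a set of at least $R^{WL/32}$ tables, no two of which are close.*

*Proof.* Fix $\rho'$, let $\rho$ be close to it, and put $\delta=\rho-\rho'$. By Lemma 2, the set of routes with $\sum_jb_j\delta(j,v_j)=0$ has more than $WL/8$ forks.

Take the two routes witnessing a fork $(j,v)$, with suffixes $y$ and $z$ after $b_j$, and subtract their two equations. The terms of the common prefix cancel. What remains determines $\delta(j,v)$ from $v$, $y$, $z$ and the values of $\delta$ on layers $j+1,\dots,L$.

As in Lemma 3, $\rho$ is therefore determined by the set of forks, a pair $(y,z)$ for each fork, and its values at the other pairs $(j,v)$. Each pair $(y,z)$ has at most $D^{2L}=\sqrt R$ possible values. So at most $2^{WL}R^{15WL/16}$ of the $R^{WL}$ tables are close to $\rho'$. Greedy selection gives at least $(R^{1/16}/2)^{WL}\ge R^{WL/32}$ tables. ∎

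### A Leaf That Detects Shifts

We use the Golay-Rudin-Shapiro strings [10]. Let $Y_0$ and $Y'_0$ be the one-symbol string $+1$, and put

$$
Y_{i+1}=Y_iY'_i,\qquad Y'_{i+1}=Y_i(-Y'_i).
$$

For $h\ge1$, let $c_h(Y)=\sum_pY[p]Y[p+h]$, summed over all $p$ for which both positions exist. Then

$$
c_h(Y_{i+1})=c_h(Y_i)+c_h(Y'_i)+\xi,\qquad c_h(Y'_{i+1})=c_h(Y_i)+c_h(Y'_i)-\xi,
$$

where $\xi$ is the sum of the at most $h$ products that cross the middle of $Y_{i+1}$. By induction, $c_h(Y_i)+c_h(Y'_i)=0$ for all $i$. Hence $|c_h(Y_i)|\le h$.

Let $Z$ be the string $Y_i$ of length $R^2$. It has an SLP of size $O(\log R)=O(L)$.

### The Grammar

In (5), let every $U_{L,u}$ generate $Z$, and replace the last rule by

$$
V_{j,v}\to U_{j,v}\ (+1)^{\rho(j,v)}\ U_{j,v}\ (+1)^{R+1-\rho(j,v)},
$$

where the powers denote runs. This gives an RLSLP of size $O(WL)$ for a string $S_\rho$.

The lengths of the variables $U$ and $V$ do not depend on $\rho$. So $S_\rho$ has one copy of $Z$ for each route $x$, starting at position $o(x)+\mathrm{shift}_\rho(x)$, where $o(x)$ does not depend on $\rho$.

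The parse tree has fewer than $|\mathcal X|$ nodes labelled by a variable $V$. The runs thus occupy at most $(R+1)|\mathcal X|$ positions, and

$$
R^2|\mathcal X|\le|S_\rho|\le(R^2+R+1)|\mathcal X|\le WD^{10L}.
$$

Let $\rho$ and $\rho'$ be tables that are not close. We bound $\sum_iS_\rho[i]S_{\rho'}[i]$. The two copies of $Z$ belonging to a route $x$ are displaced by some $h_x\le LR$, so they overlap in $R^2-h_x$ positions. The overlaps of different routes are disjoint.

An overlap contributes $R^2$ if $h_x=0$, and at most $h_x$ otherwise. At most $(LR+R+1)|\mathcal X|$ positions lie outside all overlaps. Consequently,

$$
\langle S_\rho,S_{\rho'}\rangle\le2^{-L/4}+\frac{2LR+R+1}{R^2}\le2^{-L/4}+\frac{4L}R\le2^{-L/8}.
$$

Together with Lemma 9, this proves the following.

**Lemma 10.** *Let $L\ge8$, and let $W$ be a power of four. There is a $(WL^2,\ L/8)$-code whose strings have length at most $WD^{10L}$ and RLSLPs of size $O(WL)$.*

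*Proof of Theorem 2(ii).* If $n\ge\sqrt N$, then $n\log(n/\log N)=\Theta(n\log N)$ and part (i) applies.

Otherwise, let $L=\lfloor\log N/(20\log D)\rfloor$. Let $W$ be the largest power of four for which the size bound in Lemma 10 is at most $n$. Since $N\ge n\ge C\log N$, such a $W$ exists and $L\ge8$. The strings have length at most $n\sqrt N\le N$. The code has $\beta=\Theta(n\log N)$ and $\ell=\Theta(\log N)$, so Lemma 1 gives the bound. ∎

## 7 Matching Upper Bounds

### Aligned Grammars

We skip levels of the parse tree as in [1], and cut off its top and bottom as in [6]. The only additional observation is that an aligned SLP needs no stored lengths, so a table entry takes $O(\log n)$ bits instead of $\Theta(\log N)$.

*Proof of Theorem 3.* We may assume $\tau\le N$. Let the string have length $2^h$, and say that a variable of length $2^i$ is on *level* $i$. Let $i_0\ge0$ be the largest integer with $2^{i_0}\lceil\log\sigma\rceil\le2\log n$, and let $i_1=h-\lfloor\log n\rfloor$. If $i_1\le i_0$, the string fits in $O(n\log n)$ bits and we store it explicitly.

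Otherwise, put $k=\lfloor\log\tau\rfloor$. Mark level $i_0$, and those of the levels $i_1,i_1-k,i_1-2k,\dots$ that exceed $i_0$. Besides $h$, we store:

- the sequence of at most $n$ variables on level $i_1$ of the parse tree;
- for each variable on a marked level above $i_0$, the sequence of its at most $2^k$ descendants on the next marked level;
- for each variable on level $i_0$, its string.

Packed into arrays with fixed-width rows, these take $O(\tau n\log n)$ bits. A query reads one entry per marked level, selected by the next group of bits of the position. Since $i_1-i_0\le\log\frac{N\log\sigma}{n\log n}+O(1)$, the time bound follows. ∎

### The Optimal Trade-off

We use the following result of Duyster and Kociumaka [6, Theorem 1.1], which they prove for run-length grammars. Let $g$ be the total run-length encoded size of the right-hand sides, and let $w=\Omega(\log(N\sigma))$. For any $M$ with $g\log N<Mw<N\log\sigma$, there is a data structure of $O(M)$ words with query time

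$$
O\left(1+\frac{\log(N\log\sigma/(Mw))}{\log(Mw/(g\log N))}\right).
$$

In our notation $g\le2n$. For $s\ge\max\{n\log N,w\}$, take $M=\lceil4s/w\rceil$, storing the string explicitly if it fits in $O(M)$ words. This gives $O(s)$ bits and time

$$
O\left(1+\frac{\log(2+N\log\sigma/s)}{\log(2s/(n\log N))}\right). \tag{7}
$$

*Proof of Theorem 4.* The lower bounds follow from Theorem 2, because $n\ge\log^{1+\epsilon}N$ implies $\log(n/\log N)=\Theta(\log n)$.

In all three cases the grammar can be written in $O(B)$ bits and read with $O(1+B/w)$ probes. It remains to match the second term of the minimum in $\Phi$. In case (i) this is (7). In case (ii) it is Theorem 3 with $\tau=2+s/B$.

In case (iii), the condition $s\ge B(\log N/\log n)^{1+\epsilon}$ gives $s/(n\log N)\ge(s/B)^{\epsilon/(1+\epsilon)}$, so (7) again suffices. If $n\ge N^\epsilon$, this condition holds after increasing $s$ by a constant factor. ∎

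When $n\ge w\log N$, the term $B/w$ can be dropped from $\Phi$, and Theorem 4 also holds on the word RAM.

## 8 Compressed Trees and Lempel-Ziv Parsings

Bille et al. [3] also consider an ordered tree whose balanced parenthesis sequence is given by an SLP, with nodes named by their preorder numbers. They support navigation in $O(\log N)$ time and $O(n)$ words.

Given a binary string $S$, replace each 0 by `()()` and each 1 by `(())`, and enclose the result in one more pair of parentheses. This adds $O(1)$ rules to an SLP for $S$ and describes a tree with $2|S|+1$ nodes. The symbol $S[i]$ corresponds to nodes $2i$ and $2i+1$. It is revealed by the parent or depth of $2i+1$, by the subtree size or height of $2i$, and by the lowest common ancestor of the two nodes. Theorem 1 therefore gives the following.

**Corollary 1.** *Let $w=\Theta(\log N)$ and $N^\epsilon\le n\le N^{1-\epsilon}$. For trees with at most $N$ nodes given by SLPs of size at most $n$, each of these five operations needs $\Omega(\log N)$ time in $O(n)$ words.*

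An SLP of size $n$ yields an LZ77 parsing with at most $n$ phrases [5, 18]. This parsing is also a legal LZ-End parsing [2]. Theorem 1 thus applies to both formats.

**Corollary 2.** *Let $w=\Theta(\log N)$. A data structure that stores every LZ77 parsing, or every legal LZ-End parsing, with $z$ phrases in $O(z)$ words needs $\Omega(\log N)$ time for random access in the worst case.*

## 9 Conclusions

Random access to SLP-compressed strings in linear space takes $\Theta(\log N)$ time in the worst case. The optimal trade-off is now known from linear space upwards for SLPs with $n\ge N^\epsilon$, for aligned SLPs with $n\ge\log^{1+\epsilon}N$, and for RLSLPs with $n\ge C\log N$.

The main case left open is that of general SLPs with $n=N^{o(1)}$ in about $n$ words or less. Such an SLP is described by $B=O(n\log n)$ bits, so $n$ words are superlinear in its information content. To our knowledge, no explicit static problem with $B$ input bits and $N$ queries has a cell-probe lower bound of higher order than $\log N/\log(2+s/B)$; the recent advances [11, 13] affect only the constant factor. Raising our bound (1) for general SLPs would pass this barrier. Matching it from above seems to require a data structure that does not store an exact length with every pointer.
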